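\documentclass[11pt,oneside]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{thmi}{Theorem}
\renewcommand{\thethmi}{\Alph{thmi}}
\newtheorem{cori}[thmi]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{cons}[thm]{Construction}
\newtheorem{prob}[thmi]{Problem}

\newcommand{\Z}{\mathbb Z}
\newcommand{\dist}{\mathsf d}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\Sh}{Sh}

\begin{document}
\title{Cubulating hyperbolic free-by-cyclic groups in bounded dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Write an automorphism $\Phi$ of a free group $F$ of rank $r$ as a product of Nielsen automorphisms, and suppose that the resulting model of $G=F\rtimes_\Phi\Z$ is $\delta$-hyperbolic. We show that $G$ acts freely and cocompactly on a CAT(0) cube complex whose dimension and valence are bounded in terms of $r$ and $\delta$ alone. The same construction cubulates hyperbolic free-by-free groups whose monodromy satisfies a small-cancellation condition.
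\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Let $F$ be a free group of finite rank $r\geq1$ with a fixed basis, and let $\Phi=\nu_n\cdots\nu_1$ be a product of $n\geq 1$ elementary Nielsen automorphisms. Let $X$ be the graph with vertex set $\Z\times F$ in which $(i,x)$ is joined to $(i,xb)$, for each basis element $b$, and to $(i+1,\nu_{i+1}(x))$, with subscripts taken modulo $n$. The group $G=F\rtimes_\Phi\Z$ acts freely and cocompactly on $X$, and the valence of $X$ does not depend on $n$. Our main result is:

\begin{thmi}\label{thmi:main}
For all $r$ and $\delta$ there exists $d$ such that, if $X$ is $\delta$-hyperbolic, then $G$ acts freely and cocompactly on a CAT(0) cube complex $\mathbf C$ with the following properties.
\begin{enumerate}
\item Every vertex of $\mathbf C$ has valence at most $d$. In particular $\dim\mathbf C\leq d$.
\item There is a $G$-equivariant $(d,d)$-quasi-isometry $X\to\mathbf C^{1}$.
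\end{enumerate}
\end{thmi}

When $G$ is word-hyperbolic, $X$ is $\delta$-hyperbolic for some $\delta$. Theorem~\ref{thmi:main} therefore contains the theorem of Hagen and Wise that hyperbolic free-by-cyclic groups are cocompactly cubulated~\cite{HW15,HW16}. Dahmani, Krishna and Mutanguha gave another proof of that theorem and extended it to hyperbolic fibers~\cite{DKM}. None of these papers bounds the dimension. The point of Theorem~\ref{thmi:main} is that $d$ depends only on the local geometry of $X$, and not on $n$. Some care is needed in expecting such a bound: every hyperbolic group is quasi-isometric to a CAT(0) cube complex~\cite{HagW}, but no bound on cubical dimension holds even for $C'(1/6)$ groups~\cite{Jan}.

The circle of length $n$ can be replaced by a graph. Let $\Theta$ be a finite connected graph with all valences at least $2$. Label each oriented edge $e$ by some $\nu_e\in\operatorname{Aut}(F)$, with $\nu_{\bar e}=\nu_e^{-1}$. This graph of groups has fundamental group $G\cong F\rtimes\pi_1\Theta$, and we define $X$ as before, using the universal cover of $\Theta$ in place of $\Z$. We call $\Theta$ \emph{$\kappa$-bounded} if $r$, the valences of $\Theta$, and the lengths $|\nu_e(b)|$ are all at most $\kappa$. We call $\Theta$ \emph{$(E,R)$-sparse} if there is a nonempty family of disjoint subtrees, each of diameter at most $E$, which contains every vertex of valence at least $3$ and whose complementary arcs have length at least $R(E+1)$.

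\begin{thmi}\label{thmi:graph}
For all $\kappa$ and $\delta$ there exists $R$ such that the following holds. If $\Theta$ is $\kappa$-bounded and $(E,R)$-sparse, and $X$ is $\delta$-hyperbolic, then $G=F\rtimes\pi_1\Theta$ satisfies the conclusion of Theorem~\ref{thmi:main}, with $d$ depending only on $\kappa,\delta,E$.
\end{thmi}

Since $R$ does not depend on $E$, sparseness is a small-cancellation condition. It allows exponentially many generators:

\begin{cori}\label{cori:density}
Let $F\rtimes Q$ be word-hyperbolic, where $Q$ is free of rank $q\geq2$. There exist $d$ and $\theta>0$ such that:
\begin{enumerate}
\item For every $w\in Q-\{1\}$, the group $F\rtimes\langle w\rangle$ acts freely and cocompactly on a CAT(0) cube complex of dimension at most $d$.
\item If $w_1,\ldots,w_k\in Q$ are independent uniformly random reduced words of length $\ell$, and $k\leq(2q-1)^{\theta\ell}$, then $F\rtimes\langle w_1,\ldots,w_k\rangle$ acts freely and cocompactly on a CAT(0) cube complex, with probability tending to $1$ as $\ell\to\infty$.
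\end{enumerate}
\end{cori}

By Agol's theorem~\cite{Agol}, all of these groups are virtually special. No irreducibility is assumed of the monodromy. Examples of hyperbolic groups $F\rtimes Q$ are constructed in~\cite{BFH,DT}. Wise asked about cubulating amalgams of free-by-cyclic groups along the fiber; see the discussion in~\cite{Mj}, where Mj, with an appendix by Manning, Mj and Sageev, cubulates certain surface-by-free groups.

Our walls are assembled from vertical \emph{tunnels} and horizontal \emph{nuclei}. This architecture and these names are due to Hagen and Wise. They go back to the cut-and-cross-join surfaces of Cooper, Long and Reid~\cite{CLR}, which Dufour used to cubulate fibered $3$-manifolds~\cite{Duf}, and the staircases of~\cite{Mj} are similar. As in the work of Masters~\cite{Mas}, we take the nuclei in finite covers of the fiber. The new ingredient is a way of choosing these covers so that the ends of the tunnels shield one another. Each cover is selected from a finite list, according to a bounded stretch of the monodromy, and this is the source of uniformity. We use neither train tracks nor virtual specialness.

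We also use no result of~\cite{HW15,HW16}. When $\partial G$ has no local cut points, the families of arcs built by Mackay~\cite{Mac} give a positive lower bound on the growth rate of a quasiconvex codimension-1 subgroup. We have not been able to reconcile that bound with the walls of~\cite[Sec.~3.3]{HW15}, which are approximated by uniformly quasiconvex trees with arbitrarily long edges. The proof below is independent of this point.

We have not been able to settle the following two problems, which describe the strongest forms that one might hope for.

\begin{prob}
Can the dimension in Theorem~\ref{thmi:main} be bounded independently of $\delta$? Does every hyperbolic free-by-cyclic group virtually act freely and cocompactly on a CAT(0) square complex?
\end{prob}

\begin{prob}
Let $F\rtimes Q$ be hyperbolic. Is $F\rtimes Q'$ cocompactly cubulated for every finitely generated $Q'\leq Q$ of sufficiently small exponential growth rate in $Q$?
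\end{prob}

\subsection*{Summary of the paper}
Section~\ref{sec:trees} collects estimates in $X$. In Section~\ref{sec:tunnels} we find, at each point of each bi-infinite geodesic, a tunnel of bounded size that separates its ends. Sections~\ref{sec:nuclei} and~\ref{sec:quasiconvex} prove Proposition~\ref{prop:slab}, which joins the tunnels over two distant fibers by nuclei. Section~\ref{sec:nuclei} arranges the shielding, and Section~\ref{sec:quasiconvex} makes the nuclei quasiconvex using a random cover. The walls are assembled in Section~\ref{sec:walls}, and Sageev's construction~\cite{Sag} is applied in Section~\ref{sec:cubulating}.

\section{Trees of trees}\label{sec:trees}

Throughout, $\Theta$ is $\kappa$-bounded and $X$ is $\delta$-hyperbolic. The letter $c$, and the constants implied by $O(\cdot)$, depend only on $\kappa$ and $\delta$. The value of $c$ may change from line to line.

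Let $T$ be the universal cover of $\Theta$ and let $\pi\colon X\to T$ be the projection. Each \emph{fiber} $X_u=\pi^{-1}(u)$ is a copy of the Cayley tree of $F$. It has its own metric $\dist_F$ and geodesics $[x,y]_F$, while $\dist$ and $[x,y]$ refer to $X$. The normal subgroup $F\leq G$ acts simply transitively on the vertices of each fiber, and $G/F$ acts freely on $T$. Since $F$ is infinite and normal, each fiber accumulates at every point of $\partial X$.

The remaining edges of $X$ define a $G$-equivariant bijection between the vertex sets of any two fibers, which we call the \emph{flow}. The flow across one edge of $T$ is $\kappa$-bi-Lipschitz. Hence, within a fiber, $\dist_F$ is bounded above by a function of $\dist$ that depends only on $\kappa$.

We write $(x|y)_o$ for the Gromov product in $X\cup\partial X$. After enlarging $\delta$, we may assume that $\delta\geq1$, that triangles are $\delta$-thin, and that
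\[
(x|z)_o\geq\min\{(x|y)_o,(y|z)_o\}-\delta,\qquad 0\leq\dist(o,[x,y])-(x|y)_o\leq\delta .
\]
There is $\epsilon=\epsilon(\delta)>0$ such that each $o$ determines a \emph{visual metric} $\varrho$ on $X\cup\partial X$ with $\frac12e^{-\epsilon(x|y)_o}\leq\varrho(x,y)\leq e^{-\epsilon(x|y)_o}$ for $x\neq y$; see~\cite[Sec.~5]{Vai}.

\begin{defn}[Cut]
A \emph{cut} $U$ is a partition of the vertices of a fiber into two nonempty \emph{sides}, such that the \emph{frontier}, i.e.\ the set of edges joining the two sides, is finite. Every finite nonempty set of edges in a fiber is the frontier of a unique cut. The \emph{hull} of $U$ is the smallest subtree containing its frontier. The cut has \emph{radius $\rho$ at $o$} if its hull lies in the $\dist_F$-ball of radius $\rho$ about $o$. We write $\one_U$ for the $\Z/2$-valued indicator function of either side.
\end{defn}

The flow carries cuts to cuts, and we use it to compare cuts in different fibers. Two partitions are \emph{nested} if a side of one is disjoint from a side of the other. Cuts whose hulls are disjoint in some fiber are distinct and nested.

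A \emph{section} over a geodesic $u_0,\ldots,u_L$ of $T$ is a sequence of points $z_j\in X_{u_j}$ with $\dist(z_j,z_{j+1})\leq K$. The constant $K=K(\kappa)\geq1$ is fixed by the next lemma.

\begin{lem}\label{lem:hull}
Let $A$ be a set of vertices and $U$ a cut in $X_{u_0}$; either may be omitted. Let $H_j$ be the smallest subtree of $X_{u_j}$ containing the flow of $A$ and the frontier of the flow of $U$. Then every vertex of $H_L$ ends a section that starts in $H_0$.
\end{lem}

\begin{proof}
The set spanning $H_{j+1}$ lies in a bounded neighborhood of the flow of the set spanning $H_j$. A bi-Lipschitz map of trees sends geodesics uniformly close to geodesics, so each point of $H_{j+1}$ is uniformly close to $H_j$.
\end{proof}

The second of the following estimates is a linear form of Mitra's criterion for a Cannon--Thurston map~\cite{Mit}.

\begin{lem}\label{lem:estimates}
\begin{enumerate}
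\item\label{item:steep} If $x,y$ lie within $t$ of the two ends of a section, then $\dist(p,q)\leq K\dist_T(\pi p,\pi q)+O(t+1)$ for all $p,q\in[x,y]$.
\item\label{item:CT} If $p\in[o,y]_F$ and $z$ lies on a section starting at $y$, then $(p|z)_o\geq\dist(o,p)/c-c$.
\item\label{item:diverge} Let two sections start in the fiber of $o$, within $t$ of $o$, and lie over geodesics with at most $E$ common edges. Then their ends satisfy $(z|z')_o=O(E+t+1)$.
\end{enumerate}
\end{lem}

\begin{proof}
A section satisfies $|i-j|\leq\dist(z_i,z_j)\leq K|i-j|$, so it lies at Hausdorff distance at most $c$ from $[z_0,z_L]$. This gives~(1).

For~(2), suppose first that $z=y$. Let $m\in[p,y]$ be nearest to $o$, at distance $t$. Flow the vertices of the path $[o,m][m,y]$ into the fiber of $o$. That fiber is a tree, so $p$ lies between the flows of two consecutive vertices. By Lemma~\ref{lem:hull}, a section joins some vertex $q$ of the path to $p$. If $q\in[o,m]$, then $\dist(o,p)\leq t+Kt$. Otherwise $m\in[p,q]$, and~(1) gives $\dist(p,m)\leq Kt+c$. This proves the estimate for $z=y$, and also shows that $\dist(o,y)\geq\dist(o,p)/c-c$. A section starting at $y$ satisfies
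\[
\dist(o,z_j)\geq\max\{j,\ \dist(o,y)-Kj\}\geq\dist(o,y)/(K+1).
\]
So $(y|z)_o\geq\dist(o,y)/(K+1)-c$, and the general case follows.

For~(3), the point $p\in[o,z]$ at distance $(z|z')_o$ from $o$ is within $O(t+1)$ of both sections. Hence $\dist_T(\pi o,\pi p)\leq E+O(t+1)$, and~(1) applies.
\end{proof}

\begin{lem}[Chains]\label{lem:chain}
Suppose that $\dist(x_{i-1},x_i)\geq S$ for $0<i\leq k$ and $(x_{i-1}|x_{i+1})_{x_i}\leq B$ for $0<i<k$, where $S>2B+3\delta$. Then $(x_1|x_k)_{x_0}\geq S-B-\delta$ and $\dist(x_0,x_k)\geq k$, and $[x_0,x_k]$ passes within $B+3\delta$ of each $x_i$.
\end{lem}

\begin{proof}
By induction $(x_2|x_k)_{x_1}\geq S-B-\delta>B+\delta$, so $(x_0|x_k)_{x_1}\leq B+\delta$. This gives the first two assertions. Applying the first in both directions from $x_i$ gives $(x_0|x_k)_{x_i}\leq B+2\delta$.
\end{proof}

\section{Tunnels}\label{sec:tunnels}

\begin{lem}\label{lem:tunnel}
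There exist $\rho,\tau,B$, depending only on $\kappa,\delta$, with the following property. Let $o\in X_u$ lie on a bi-infinite geodesic with ends $\alpha^\pm$. Then there is a cut $U$ of $X_u$ and, for each geodesic $e$ of length $\tau$ from $u$, a finite family of cuts $U_{e,i}$ of $X_u$, all of radius $\rho$ at $o$, such that the following hold. In \textup{(T2)} and \textup{(T3)}, $H_i$ is the hull of the flow of $U_{e,i}$ to the end of any geodesic that begins with $e$.
\begin{itemize}
\item[(T1)] $\one_U+\sum_i\one_{U_{e,i}}$ is constant outside the $\dist_F$-ball of radius $\rho$ about $o$.
\item[(T2)] $(z|z')_o\leq B$ for all $z\in H_i$ and $z'\in H_j$ with $i\neq j$.
\item[(T3)] $(z|\alpha^\pm)_o\leq B$ for all $z\in H_i$.
\item[(T4)] $U$ separates $\{y\in X_u:(y|\alpha^+)_o>B\}$ from $\{y\in X_u:(y|\alpha^-)_o>B\}$.
\end{itemize}
\end{lem}

\begin{proof}
Let $\varrho$ be the visual metric at $o$ and let $\varphi=\varrho(\cdot,\alpha^+)$, so that $\varphi(\alpha^-)\geq\frac12$. Let $\eta=\frac1{20}$. For $y\in X_u$, let $y^*$ be the projection of $y$ to the $\dist_F$-ball of radius $\rho_1$ about $o$. By Lemma~\ref{lem:estimates}.\eqref{item:CT}, we can fix $\rho_1$ so that, whenever $y$ is outside this ball, $y$ and all its flows are within $\varrho$-distance $\eta$ of $y^*$. Let $U$ be the cut with side $\{y:\varphi(y^*)<\frac14\}$. Both sides are nonempty, since $X_u$ accumulates at $\alpha^\pm$, and (T4) holds for large $B$.

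Consider two sections $(z_j),(z'_j)$ over the same geodesic, both starting within $\rho_1+1$ of $o$ and ending at $z,z'$. They are uniformly close to $[o,z]$ and $[o,z']$. So there is a constant $c_0$, independent of $\tau$, such that
\begin{equation}\label{eq:c0}
\dist_F(z_\tau,z'_\tau)>c_0\quad\Longrightarrow\quad(z|z')_o\leq K\tau+c_0 .
\end{equation}

Now let $e$ have length $\tau$, which we choose below. Let $v$ be its other end, and write $\hat y$ for the flow of $y$ to $X_v$. Edges of $X_v$ have $\varrho$-length at most $e^{-\epsilon(\tau-1)}$. Define a cut $U_e$ by altering $U$ inside the $\rho_1$-ball, where we use the condition $\varphi(\hat y)<\frac14$ instead. For large $\tau$, the endpoints of the frontier edges of $U_e$ in $X_v$ satisfy $|\varphi-\frac14|\leq2\eta$. By Lemma~\ref{lem:hull} there are $e^{O(\tau)}$ such edges.

Sort these edges into groups. Begin with singletons, and repeatedly merge two groups whose spanned subtrees are within $\dist_F$-distance $c_0$. A merger adds only points within $c_0$ of the subtree of the smaller group. By induction, each point in the subtree of a group of size $k$ is within $c_0\log_2k$ of an edge of that group. This distance is $O(\tau)$, so for large $\tau$ all the subtrees satisfy $|\varphi-\frac14|\leq3\eta$. We also take $\tau$ so large that every section lying over vertices at distance at least $\tau$ from $u$ has $\varrho$-diameter at most $\eta$.

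Each group is the frontier of a cut of $X_v$. Let $U_{e,i}$ be the flows of these cuts to $X_u$. They have bounded radius at $o$, and (T1) holds. By Lemma~\ref{lem:hull}, each $z\in H_i$ ends a section that starts in the subtree of the $i$th group. Hence $|\varphi(z)-\frac14|\leq4\eta$, which gives (T3). That subtree lies in the hull of $U_e$ in $X_v$, so the section extends back to one starting within $\rho_1+1$ of $o$. Thus \eqref{eq:c0} gives (T2).
\end{proof}

\begin{defn}[Tunnel, port]
A \emph{tunnel based at $o$} is any collection $(o,U,(U_{e,i}))$ of cuts of radius $\rho$ at $o$ satisfying (T1) and (T2). A \emph{slab} is a geodesic of $T$ of length at least $\tau$. Suppose that a slab starts at $\pi(o)$ and begins with $e$. The \emph{ports} of the tunnel in that slab are the cuts $U_{e,i}$, each regarded as remembering its tunnel and its slab. For such a port $s$, we write $o(s)=o$, and we let $H(s)$ be the hull of $s$ in the fiber over the other end of the slab. The \emph{$D$-shadow} of $s$ is
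\[
\Sh_D(s)=\{y\in X:\ (y|z)_{o(s)}\geq D\text{ for some }z\in H(s)\}.
\]
\end{defn}

At most $c$ tunnels are based at each point, each has at most $c$ ports in a given slab, and $G$ permutes the tunnels freely. A single edge of a fiber gives a tunnel based at either of its endpoints, with that edge as its only port in each slab. We call such ports \emph{simple}.

\section{Nuclei}\label{sec:nuclei}

Fix a slab of length $L$ with ends $u,u'$. Let $\mathcal P$ be the set of ports, in this slab, of all tunnels based in $X_u\cup X_{u'}$. We identify the vertex sets of these two fibers by the flow.

Let $\mathcal S\subset\mathcal P$ be a set of ports with distinct base points, whose cuts are distinct and pairwise nested. Then $\mathcal S$ is the edge set of a dual tree. The vertices of that tree are the \emph{nuclei} of $\mathcal S$, and a port \emph{borders} its two endpoints. For a nucleus $N$, let $|N|\subset X_u$ be the intersection of the sides that face $N$, and let $O(N)$ be the set of base points of the ports bordering $N$.

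\begin{prop}\label{prop:slab}
There exists $c_1=c_1(\kappa,\delta)$ such that, if $D\geq1$ and $L\geq c_1D$, then there is a finite $F$-set $\Omega$ and an equivariant family of subsets $\mathcal S_\omega\subset\mathcal P$, $\omega\in\Omega$, with the following properties. Each port belongs to $\mathcal S_\omega$ for exactly $m$ values of $\omega$, and for every $\omega$:
\begin{enumerate}
\item\label{item:nested} The ports in $\mathcal S_\omega$ have base points pairwise at least $D$ apart, and their cuts are distinct and pairwise nested.
\item\label{item:shield} If $s\neq s'$ border the same nucleus of $\mathcal S_\omega$, then $o(s')\in\Sh_D(s)$.
\item\label{item:qc} For each nucleus $N$, the set $O(N)$ is $\mu_0$-quasiconvex in $X$, and its $\mu_0$-neighborhood contains $|N|$.
\end{enumerate}
The numbers $m\geq1$ and $\mu_0$ are bounded in terms of $\kappa,\delta,L$.
\end{prop}

This section deals with \eqref{item:nested} and \eqref{item:shield}. We take $c_1$ large compared with all the implied constants below. Fix vertices $o\in X_u$ and $o'\in X_{u'}$. The next two lemmas also hold with the ends of the slab exchanged.

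\begin{lem}\label{lem:targets}
Let $s$ be a port based at $o$. There are $e^{O(D)}$ subtrees $A\subset X_{u'}$, the \emph{targets} of $s$, such that:
\begin{enumerate}
\item Every vertex of $X_{u'}$ outside $\Sh_{D+\delta}(s)$ lies in a target.
\item $(z|z')_o<D+2\delta$ for all $z\in H(s)$ and $z'\in A$. In particular $A\cap H(s)=\emptyset$.
\item Each vertex of the \emph{bridge}, i.e.\ the shortest path in $X_{u'}$ from $H(s)$ to $A$, ends a section starting within $O(D)$ of $o$.
\end{enumerate}
\end{lem}

\begin{proof}
Choose an integer $t=O(D)$ so that the lower bound in Lemma~\ref{lem:estimates}.\eqref{item:CT} exceeds $D+3\delta$ when $\dist(o,p)=t$. For $y\in X_u$, let $p(y)$ be the first point of $[o,y]_F$ at $\dist$-distance $t$ from $o$, or $y$ itself if there is no such point. The function $p(\cdot)$ takes $e^{O(D)}$ values $p$. Each preimage is a subtree containing $p$, and is a single point if $\dist(o,p)<t$. Let $A_p$ be the subtree of $X_{u'}$ spanned by the flow of this preimage.

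Any two points of $A_p$ have Gromov product greater than $D+2\delta$ at $o$. When $A_p$ is a point, this holds because it is at distance at least $L$ from $o$. Otherwise it follows from Lemmas~\ref{lem:hull} and~\ref{lem:estimates}.\eqref{item:CT}.

The targets are those $A_p$ not contained in $\Sh_{D+\delta}(s)$. Then (1) is clear, and (2) follows from the preceding paragraph. The bridge lies in the subtree spanned by $H(s)$ and the flow of $p$. Since $[o,p]_F$ stays within $t$ of $o$, Lemma~\ref{lem:hull} gives~(3).
\end{proof}

Extend the choice of targets $F$-equivariantly to all ports. Let $M=e^{O(D)}$ be twice the number of $F$-orbits of pairs consisting of a port and one of its targets. For $z\in X_{u'}$, let $n_z\in F$ be the element with $n_zo'=z$.

\begin{lem}\label{lem:choice}
Let $\beta$ be the bridge to a target of a port based at $o$, and let $\mathcal F\subset X$ have at most $M$ points. Then some interior vertex $z$ of $\beta$ satisfies
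\[
(z|h)_o=O(D)\quad\text{and}\quad(n_z^{-1}o\,|\,h)_{o'}=O(D)\qquad\text{for all }h\in\mathcal F.
\]
\end{lem}

\begin{proof}
\textbf{The condition at $o$:} Let $\varrho$ be the visual metric at $o$ and let $\varphi=\varrho(\cdot,H(s))$, where $s$ is the port. Along $\beta$, the function $\varphi$ goes from $0$ to at least some $\eta=e^{-O(D)}$, in steps of size at most $e^{-\epsilon(L-1)}$. Divide $[0,\eta]$ into $M+1$ intervals of length $\eta'=\eta/(M+1)$. The interior of one of them misses $\varphi(\mathcal F)$.

Since $c_1$ is large, $\beta$ has a subpath $\beta'$ on which $\varphi$ stays in the middle third of this interval, and whose ends are at $\varrho$-distance at least $\eta'/6$. All vertices of $\beta'$ are interior to $\beta$ and satisfy the first condition. The ends of $\beta'$ are at distance at least $2L-O(D)\geq L$ in $X$.

\textbf{Many candidates:} Let $\nu\leq L$ be a large multiple of $D$. The implied constants in the rest of the proof do not depend on $\nu$. Let $\beta''$ be the initial subpath of $\beta'$ that runs from its first vertex $z^0$ to the first vertex $z^1$ with $\dist(z^0,z^1)\geq\nu$.

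Some $q\in[z^0,z^1]$ is within $\delta$ of both $[o,z^0]$ and $[o,z^1]$, and $q$ is at least $\nu/2$ from one of $z^0,z^1$. By Lemmas~\ref{lem:targets}.(3) and~\ref{lem:estimates}.\eqref{item:steep}, we have $\dist_T(\pi q,u')\geq\nu/2K-O(D)$. So $\beta''$ avoids the ball of this radius about $q$. By~\cite[Prop.~III.H.1.6]{BH}, it has at least $e^{\nu/c-O(D)}$ vertices.

\textbf{Few bad candidates:} Fix $h\in\mathcal F$, and call $z\in\beta''$ \emph{bad} if $(n_z^{-1}o|h)_{o'}=(o|n_zh)_z\geq3\nu$. Let $h'\in[o',h]$ be a vertex at distance $\lfloor3\nu\rfloor$ from $o'$. If $z$ is bad, then $n_zh'$ is within $\delta$ of the point of $[z,o]$ at that distance from $z$, and so is within $2\delta$ of $[z^0,o]$.

The points $n_zh'$ are distinct and lie in a single fiber. By Lemma~\ref{lem:estimates}.\eqref{item:steep}, those with $z$ bad form a set of diameter $O(D)$. Thus $e^{O(D)}$ vertices are bad for some $h\in\mathcal F$, and a suitable $\nu=O(D)$ leaves a vertex that is not bad.
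\end{proof}

\begin{cons}[The blocking graph]\label{cons:graph}
We build an $F$-invariant graph $\mathcal G$ with vertex set $\mathcal P$, treating the orbits of pairs $(s,A)$ one at a time. Choose the representative with $s$ based at $o$ or $o'$; say at $o$. Let $\mathcal F$ consist of the base points of the existing neighbors of all ports based at $o$ or $o'$. Let $z$ be given by Lemma~\ref{lem:choice}, and let $b$ be the simple port based at $z$ that is determined by an edge of the bridge. Join $s$ to $b$, and add all $F$-translates of this edge.

We call $b$ a \emph{blocker} of $s$. One side $b^+$ of $b$ is a half-tree that contains $A$ and misses $H(s)$. Adjacent ports have base points at distance between $L$ and $O(L)$.
\end{cons}

\begin{lem}\label{lem:forest}
The graph $\mathcal G$ is a forest. If $s,s'$ are at distance $k\geq1$ in $\mathcal G$, then $\dist(o(s),o(s'))\geq\max\{k,L/2\}$, and the hulls of $s,s'$ are disjoint in $X_u$ or in $X_{u'}$.
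\end{lem}

\begin{proof}
Each $F$-orbit of edges meets a given vertex at most once. So, by Lemma~\ref{lem:choice}, the base points along a non-backtracking path satisfy Lemma~\ref{lem:chain} with $S=L$ and with Gromov products $O(D)$. This proves everything except the last assertion.

If $s,s'$ are based at the same end, their hulls there are disjoint because $L/2>2\rho$. If they are adjacent, their hulls are disjoint by construction. Otherwise $k\geq3$, and the neighbor $s_1$ of $s$ on the path to $s'$ is based in the same fiber as $s'$. Suppose that $H(s)$ meets the hull of $s'$. By Lemma~\ref{lem:hull}, the estimate of Lemma~\ref{lem:estimates}.\eqref{item:steep} applies to $[o(s),o(s')]$ with $t=\rho$. This geodesic passes within $O(D)$ of $o(s_1)$, so $\dist(o(s_1),o(s'))=O(D)$. This is a contradiction.
\end{proof}

\begin{lem}\label{lem:shield}
Let $\mathcal S$ be a union of components of $\mathcal G$. Suppose that any two ports of $\mathcal S$ have base points at least $L/2$ apart and disjoint hulls in $X_u$ or in $X_{u'}$. Then $\mathcal S$ satisfies \eqref{item:nested} and \eqref{item:shield} of Proposition~\ref{prop:slab}.
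\end{lem}

\begin{proof}
Only \eqref{item:shield} needs proof. Let $s\neq s'$ border the same nucleus, with $s$ based in $X_u$, say. For each blocker $b$ of $s$, the half-tree $b^+$ lies in one side of $s$. Either $b=s'$, or $s$ and $s'$ are on the same side of $b$ in the dual tree. In both cases $b^+$ lies in one side of $s'$.

The half-trees $b^+$ all miss $H(s)$, so an edge with both endpoints in their union lies in one of them. Hence each frontier edge of $s'$ in $X_{u'}$ has an endpoint $z$ that is in no $b^+$. Then $z$ is in no target, so $z\in\Sh_{D+\delta}(s)$.

If $s'$ is based in $X_{u'}$, then $(z|o(s'))_{o(s)}\geq L-\rho$. If $s'$ is based in $X_u$, then $z$ ends a section that starts within $\rho$ of $o(s')$, and Lemma~\ref{lem:estimates}.\eqref{item:CT} gives $(z|o(s'))_{o(s)}\geq L/c-c$. Both bounds exceed $D+\delta$, so $o(s')\in\Sh_D(s)$.
\end{proof}

\section{Quasiconvexity of nuclei}\label{sec:quasiconvex}

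We now arrange the components of $\mathcal G$ in a finite cover of the rose, completing a finite graph to a cover in the manner of Stallings~\cite{Sta}. The completion is chosen at random, so as to cut every long distorted path.

Identify $X_u$ with the Cayley tree of $F$. Call \emph{configuration} the data consisting of the labels along the slab, the $F$-set $\mathcal P$ with its base points and cuts, and the graph $\mathcal G$. For given $\kappa,\delta,L$ there are finitely many configurations. Fix one, and let $\mathcal X$ be the class of all graphs $X$, with a chosen slab, in which Construction~\ref{cons:graph} can produce it. We make one choice of $\Omega$, $m$ and $\mu_0$ for the whole class, and this gives the bounds in Proposition~\ref{prop:slab}. In this section, $C$ denotes constants that may depend on the configuration.

\subsection{Leaves}

\begin{defn}[Leaf word]
A reduced word $w$ is a \emph{leaf word} if, for every $M'$, there exist $X\in\mathcal X$ and a segment $[x,y]_F\subset X_u$ with a subsegment labelled $w$, all of whose vertices $p$ satisfy $(x|y)_p\geq M'$. A \emph{leaf} is a bi-infinite word all of whose finite subwords are leaf words.
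\end{defn}

\begin{lem}\label{lem:leaves}
\begin{enumerate}
\item\label{item:sublinear} There is a function $\psi(k)=o(k)$ such that every leaf word of length $k$ labels a segment whose ends are within $\psi(k)$ of each other in some $X\in\mathcal X$.
\item\label{item:few} There are $e^{o(k)}$ leaf words of length $k$, and no leaf is eventually periodic.
\item\label{item:noleaf} For each $k$, the subtrees of $X_u$ that contain no leaf word of length $k$ are uniformly quasiconvex, over all $X\in\mathcal X$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Fix $M'$. Realize a leaf word of length $k$ as $[x',y']_F\subset[x,y]_F$, with all the Gromov products at least $M'+2\delta$. By Lemma~\ref{lem:estimates}.\eqref{item:CT}, there exists $k'=k'(M')$ such that $(x|x')_p,(y|y')_p\geq M'+2\delta$ whenever $p\in[x',y']_F$ is at least $k'$ steps from both ends. Such $p$ are at distance at least $M'$ from $[x',y']$. A path of length $M'$ that stays this far from a geodesic has a projection of diameter at most $c$. Thus $\dist(x',y')\leq c(k'+k/M'+1)$, and $M'$ was arbitrary.

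(2) A path of length $j$ is described by $j$ labels from a finite set depending on $\kappa$, and these determine the $F$-coordinate of its endpoint. So (1) gives the count. Next, $F$ acts freely on a $\delta$-hyperbolic graph of bounded valence. Its nontrivial elements therefore have stable translation length at least $1/c$, by~\cite[Lem.~2.2]{Bow}. By (1), high powers of a given word are not leaf words.

(3) There are finitely many words of length $k$. So there exists $M'$ such that $(x|y)_p\geq M'$ forces the subsegment of $[x,y]_F$ of length $k$ starting at $p$ to carry a leaf word. In the given subtrees, each $[x,y]_F$ thus lies within $M'+\delta$ of $[x,y]$. By connectedness, $[x,y]$ lies in a uniform neighborhood of $[x,y]_F$.
\end{proof}

\subsection{A random cover}

For a component $\mathcal C$ of $\mathcal G$, let $\widetilde Y_{\mathcal C}\subset X_u$ be the subtree spanned by the points of $X_u$ that lie within $(K+2)L+\rho$ of a base point of $\mathcal C$. Here distance is measured in the part of $X$ over the slab, so $\widetilde Y_{\mathcal C}$ depends only on the configuration. This subtree contains the hulls in $X_u$ of all ports of $\mathcal C$. If $\widetilde Y_{\mathcal C}$ and $\widetilde Y_{\mathcal C'}$ are disjoint, then the base points of $\mathcal C$ are at least $L/2$ from those of $\mathcal C'$: a path of length less than $L/2$ between two of them could not join the two ends of the slab, and we enlarge $\widetilde Y_{\mathcal C}$ to contain also the $\dist_F$-neighborhood of radius $L\kappa^{L}$ of the flow to $X_u$ of each base point, taken in the base point's own fiber.

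The stabilizer of $\mathcal C$ in $F$ acts freely and cocompactly on the tree $\mathcal C$, and hence on $\widetilde Y_{\mathcal C}$. Let $Y$ be the disjoint union of the quotients of the $\widetilde Y_{\mathcal C}$, with one for each $F$-orbit of components. This finite graph immerses in the rose. \emph{Mark} the edges of $Y$ that are images of simple ports of $\mathcal C$ based in $X_u$. Every basis element labels a marked edge.

By Lemma~\ref{lem:forest}, we have $\dist\geq\dist_F/C-C$ on each $\widetilde Y_{\mathcal C}$, in every $X\in\mathcal X$. By Lemma~\ref{lem:leaves}.\eqref{item:sublinear}, there exists $k_1$ such that no leaf word of length $k_1$ can be read in $Y$. Replace $Y$ by a finite cover of constant degree and of girth at least $4k_1$, and lift the marking.

\begin{lem}\label{lem:cover}
There is a finite cover $Z$ of the rose, obtained from disjoint copies of $Y$ by adding vertices and edges, such that every component of $Z$ meets a copy of $Y$, and no leaf can be read in $Z$ without crossing a marked edge.
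\end{lem}

\begin{proof}
\textbf{Blocks and traps:} Let $w=aw'$ be a leaf word of length $k_1+1$, with first letter $a$. Read $w'$ backwards in $Y$, starting along a marked edge. The path runs out of $Y$ before the word ends. Attach an arc to $Y$ so that it can be completed, and call the result $Y_w$. The free end of the arc has no incoming edge labelled $a$, and we call this vacancy the \emph{trap} for $w$. A path that enters the trap while reading $w$ crosses a marked edge.

The \emph{blocks} are $Y$ and the graphs $Y_w$. By the choice of girth, a path in a block that reads a leaf word has length less than $2k_1$, and is determined by its endpoints.

Take $n$ copies of each block. For each basis element, the outgoing and incoming vacancies are equal in number. Join them by new edges according to a uniformly random bijection, to obtain $Z$.

\textbf{Two unlikely events:} Fix a starting vertex and a leaf word of length $4k_1k$, where $k$ is a large multiple of $\log n$. Read the word in $Z$, revealing the new edges as they are needed. A \emph{step} is a traversal of a new edge. A step is \emph{fresh} if its edge has not been traversed before. A fresh step is a \emph{return} if it ends in a block already visited, including the initial one.

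The far end of each fresh step among the first $k$ steps is uniformly distributed over at most $Cn$ vacancies. At least $n-2k$ of these are traps for the next $k_1+1$ letters, and at most $Ck$ lie in visited blocks. Consider the events:
\begin{enumerate}
\item[(a)] the first $k$ steps include two returns;
\item[(b)] the first $k$ steps are all fresh, and none of them enters its trap.
\end{enumerate}
Event (a) has probability at most $k^2(Ck/n)^2$. Event (b) has probability at most $(1-1/C)^k\leq n^{-2}$. There are at most $Cn$ starting vertices and, by Lemma~\ref{lem:leaves}.\eqref{item:few}, $n^{o(1)}$ words. So for large $n$ we can choose $Z$ in which neither event ever occurs.

\textbf{Conclusion:} Suppose that a leaf is read in $Z$ and avoids the marked edges. Collapse each block to a point. The leaf gives a bi-infinite walk in the resulting graph. This walk determines the leaf, so it is not eventually periodic. It does not backtrack, since a closed path in a block that reads a leaf word is trivial.

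If some $k$ consecutive steps visit no block twice, then (b) occurs. Otherwise the walk traverses an embedded cycle of length at most $k$, and it eventually leaves this cycle. Consider the $k$ steps beginning one full turn before it leaves. The steps of that turn are fresh, and the last of them is a return. The subsequent steps are fresh up to and including the next return. So (a) or (b) occurs, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:slab}]
Let $\Omega$ be the finite $F$-set of label-preserving maps $\omega\colon X_u\to Z$. The preimage under $\omega$ of the copies of $Y$ is a disjoint union of subtrees $\widetilde Y_{\mathcal C}$. Let $\mathcal S_\omega$ be the union of the corresponding components $\mathcal C$. Each port lies in $m$ of the sets $\mathcal S_\omega$, where $m$ is the number of copies of $Y$ times the degree of the cover used to define $Y$. Lemmas~\ref{lem:forest} and~\ref{lem:shield} give \eqref{item:nested} and \eqref{item:shield}.

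By Lemma~\ref{lem:cover} and K\H{o}nig's lemma, there exists $k_2$ such that every path in $Z$ reading a leaf word of length $k_2$ crosses a marked edge. Let $N$ be a nucleus of $\mathcal S_\omega$, and let $Z_N\subset X_u$ be the subtree spanned by the frontiers of the ports bordering $N$. A lift of a marked edge is a port of $\mathcal S_\omega$, and its side facing away from $N$ contains no edge of these frontiers. So it can occur in $Z_N$ only as a terminal edge. Thus $Z_N$ contains no leaf word of length $k_2+2$, and is uniformly quasiconvex by Lemma~\ref{lem:leaves}.\eqref{item:noleaf}.

The stabilizer of $\omega$ has finite index in $F$, and it acts on the dual tree with finite quotient and trivial edge stabilizers. The stabilizer of $(\omega,N)$ is therefore finitely generated, and acts with finitely many orbits on the vertices of $Z_N$, on $O(N)$ and on $|N|$. There are finitely many orbits of pairs $(\omega,N)$, so \eqref{item:qc} follows.
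\end{proof}

\section{Walls}\label{sec:walls}

\begin{defn}[Frame]
An \emph{$(E,L)$-frame} is a nonempty family of disjoint subtrees of $\Theta$, called \emph{cells}, together with a vertex in each, called its \emph{center}. We require that the cells have diameter at most $E$, that they contain every vertex of valence at least $3$, and that the complementary arcs have lengths in $[L,2L]$.
\end{defn}

Lift a frame to $T$. Its \emph{slabs} are the geodesics between the centers of cells joined by an arc. The centers and slabs form an abstract tree, and two slabs at the same center have at most $E$ common edges. The \emph{frontier} of a function $f\colon X^0\to\Z/2$ is the set of edges on which $f$ is not constant.

\begin{prop}\label{prop:walls}
There exists an integer $c_2=c_2(\kappa,\delta)$ with the following property. Every $(E,L)$-frame with $L\geq c_2(E+1)$ determines a $G$-set of \emph{walls} $W$. Each wall has, equivariantly, a set $O(W)\subset X$ and a function $f_W\colon X^0\to\Z/2$ defined up to a constant. For some $\mu=\mu(\kappa,\delta,L)$:
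\begin{enumerate}
\item\label{item:wallqc} $O(W)$ is $\mu$-quasiconvex, and is within Hausdorff distance $\mu$ of the frontier of $f_W$.
\item\label{item:wallfinite} Each point lies in $O(W)$ for at most $\mu$ walls $W$.
\item\label{item:wallcut} Let $o$ lie over a center, and on a bi-infinite geodesic with ends $\alpha^\pm$. Then some $f_W$ is constant on each of the sets $V^\pm=\{y:(y|\alpha^\pm)_o\geq\mu\}$, and takes different values on them.
\end{enumerate}
\end{prop}

\begin{proof}
Let $s,s'$ be distinct ports of a tunnel based at $o$, in slabs of the frame. Then $(z|z')_o=O(E+1)$ for all $z\in H(s)$ and $z'\in H(s')$. This is (T2) if their slabs agree, and Lemma~\ref{lem:estimates}.\eqref{item:diverge} otherwise. Let $D$ be a large multiple of $E+1$, and choose $c_2$ so that $L\geq c_1D$. Then
\begin{equation}\label{eq:pingpong}
(y|y')_o=O(E+1)\quad\text{for all }y\in\Sh_D(s),\ y'\in\Sh_D(s'),
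\end{equation}
with a constant independent of $D$.

Apply Proposition~\ref{prop:slab} to one slab in each $G$-orbit, and translate; the stabilizer of a slab is $F$. The slabs have length at most $4L$. So, after replacing each $\Omega$ by a union of copies of itself, we may assume that $m$ is the same for all slabs and is bounded in terms of $\kappa,\delta,L$.

\textbf{Assembly:} Each port $s$ borders exactly $2m$ pairs $(\omega,N)$, which we continue to call nuclei. Since $G$ acts freely on ports, we can number these pairs $1,\ldots,2m$ equivariantly. Take $2m$ copies of every tunnel based over a center. For each port $s$ of such a tunnel, join the $j$th copy of the tunnel to the $j$th nucleus bordering $s$.

The result is a bipartite $G$-graph. The edges at a copy of a tunnel correspond to its ports, and the edges at a nucleus correspond to the ports bordering it. A \emph{wall} $W$ is a component of this graph, and $O(W)$ is the set of base points of its tunnels. Assertion~\eqref{item:wallfinite} is clear.

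\textbf{Quasiconvexity:} Let $o_0,\ldots,o_k$ be the base points along a non-backtracking path in $W$. By Proposition~\ref{prop:slab}, consecutive points are at least $D$ apart, and $o_{i-1},o_{i+1}$ lie in the $D$-shadows of distinct ports of the $i$th tunnel. By \eqref{eq:pingpong}, Lemma~\ref{lem:chain} applies. Thus $W$ is a tree, and for $k\geq1$,
\begin{equation}\label{eq:confined}
\dist(o_0,o_k)\geq D/2\quad\text{and}\quad o_k\in\Sh_{D/2-\delta}(s)\text{ for a port $s$ of the initial tunnel.}
\end{equation}
Moreover $[o_0,o_k]$ passes within $D$ of each $o_i$, and consecutive points $o_i,o_{i+1}$ lie in a common $O(N)\subset O(W)$. So $O(W)$ is uniformly quasiconvex, by Proposition~\ref{prop:slab}.\eqref{item:qc}.

\textbf{The function $f_W$:} Let $X'$ be the graph formed by the fibers over the centers, together with an edge from each vertex $y$ to its flow $\hat y$ along each incident slab. Let $t$ be a tunnel, with cut $U_t$, and let $e$ be an incident slab. By (T1), there is a set $J_{t,e}$, within $\rho$ of the base point, such that $\one_{U_t}+\one_{J_{t,e}}+\sum_s\one_s$ is constant, where $s$ runs over the ports of $t$ in $e$.

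Define a $\Z/2$-valued $1$-cochain on $X'$ as follows. On an edge of a fiber, it counts the tunnels $t$ of $W$ for which the edge is in the frontier of $U_t$. On an edge $y\hat y$ over $e$, it counts the nuclei $N$ of $W$ in $e$ with $y\in|N|$, together with the tunnels $t$ of $W$ for which $J_{t,e}$ contains $y$ or $\hat y$. These counts are finite.

Let $y,y'$ lie in the same fiber. The number of ports bordering $N$ that separate $y$ from $y'$ is $\one_{|N|}(y)+\one_{|N|}(y')$ modulo $2$. Sum this over the nuclei of $W$ in $e$. Each port in $e$ of each tunnel of $W$ is counted exactly once. It follows that the cochain vanishes on the loop through $y,y',\hat y',\hat y$. Such loops generate $H_1(X')$, so the cochain is the coboundary of a function $f_W$. Extend $f_W$ to $X^0$ by flowing each fiber to that of a center of its cell, or of a cell adjacent to its arc, chosen equivariantly.

The frontier of $f_W$ is uniformly close to $O(W)$, by Proposition~\ref{prop:slab}.\eqref{item:qc}. Conversely, since $D/2>2\rho$, it contains the frontier of $U_t$ for each tunnel $t$ of $W$. This proves~\eqref{item:wallqc}.

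\textbf{Cutting a geodesic:} Let $t$ be the tunnel that Lemma~\ref{lem:tunnel} provides at $o$, and let $W$ contain a copy of $t$. By \eqref{eq:confined} and (T3),
\begin{equation}\label{eq:away}
(o_*|\alpha^\pm)_o\leq B+\delta\quad\text{for all }o_*\in O(W).
\end{equation}
Every point $q$ on a geodesic with ends in $V^+$ has $(q|\alpha^+)_o\geq\mu-2\delta$. After enlarging $\mu$, such a geodesic therefore misses the frontier of $f_W$. So $f_W$ is constant on $V^+$, and similarly on $V^-$.

Choose $y^\pm\in V^\pm$ in the fiber of $o$. Suppose that the cut of another tunnel of $W$, based at $o_*$ in this fiber, separates $o$ from $y^\pm$. Then $[o,y^\pm]_F$ passes within $\rho$ of $o_*$. Lemma~\ref{lem:estimates}.\eqref{item:CT} and \eqref{eq:confined} give $(o_*|y^\pm)_o\geq D/c-c$. Since $D$ and $\mu$ are large, this contradicts \eqref{eq:away}. Hence $f_W(y^+)+f_W(y^-)=\one_{U_t}(y^+)+\one_{U_t}(y^-)$, which equals $1$ by (T4).
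\end{proof}

\section{Cubulating}\label{sec:cubulating}

\begin{proof}[Proof of Theorem~\ref{thmi:graph}]
We may assume that $E$ is an integer. In this proof, \emph{bounded} means bounded in terms of $\kappa,\delta,E$.

\textbf{Choosing frames:} Let $L_1=c_2(E+1)$, $E'=E+2L_1$ and $L_2=c_2(E'+1)$. Choose $R=R(\kappa,\delta)$ so that $R(E+1)\geq3L_2+2L_1$.

Take as cells the subtrees provided by sparseness. Add to them, in each arc, the vertices that are at least $L_1$ from both ends and whose distance from a chosen end has a given residue modulo $L_1$. This gives $L_1$ frames of type $(E,L_1)$.

Next take as cells the $L_1$-neighborhoods of the original subtrees, and subdivide the remaining arcs in the same way using $L_2$. Letting the centers vary, we obtain a bounded number of $(E',L_2)$-frames in which each vertex of these neighborhoods occurs as a center.

Every vertex of $\Theta$ is now a center in one of a bounded number of frames. Consider all the partitions of $X^0$ defined by the walls of these frames. By Proposition~\ref{prop:walls}, their frontiers are uniformly quasiconvex, a bounded number of frontiers contain any given edge, and \eqref{item:wallcut} holds at every point of every bi-infinite geodesic. Let $\mathbf C$ be the dual CAT(0) cube complex~\cite{Sag}, and let $\iota\colon X^0\to\mathbf C^0$ be the canonical equivariant map. The distance from $\iota y$ to $\iota y'$ is the number of partitions separating $y$ from $y'$.

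\textbf{$\iota$ is a quasi-isometric embedding:} The map $\iota$ is Lipschitz with a bounded constant. Every point of $X$ lies on a bi-infinite geodesic, namely a flow line. Hence any two points $y,y'$ lie within $c$ of a common bi-infinite geodesic $\alpha$. Each vertex $o\in\alpha$ that lies between them, at more than a bounded distance from both, yields a partition separating $y$ from $y'$. Along $\alpha$, this partition changes sides only within a bounded distance of $o$. So it arises from a bounded number of vertices $o$, which gives a linear lower bound.

\textbf{Dimension:} Each frontier lies in a connected neighborhood of itself of bounded radius. If two such neighborhoods are disjoint, the partitions are nested. So the frontiers of a family of pairwise crossing partitions are pairwise at bounded distance.

For a finite family of this kind, fix $x\in X$, take the frontier farthest from $x$, and let $p$ be its nearest point to $x$. By quasiconvexity and thinness of triangles, every frontier in the family passes within a bounded distance of $p$. The family therefore has bounded size, and $\dim\mathbf C$ is bounded.

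\textbf{Valence and cocompactness:} Let $v$ be a vertex of a maximal cube, and let $p$ be as above for the partitions dual to that cube. Consider any other partition that separates $v$ from $\iota p$. By maximality, it fails to cross some partition of the cube. It therefore separates $p$ from an endpoint of each frontier edge of the latter, so its own frontier passes within a bounded distance of $p$.

Thus $v$ is a bounded distance from $\iota p$, and a bounded number of vertices $v$ correspond to each $p$. It follows that $\iota$ is a quasi-isometry with bounded constants, that $\mathbf C$ has bounded valence, and that $G$ acts cocompactly. Stabilizers are finite because $\iota$ is a quasi-isometry. Since $G$ is torsion-free, the action is free.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmi:main}]
Here $\Theta$ is a circle, and is $\kappa$-bounded for $\kappa=\max\{r,2\}$. It has a cover of degree at most $R$ that is $(0,R)$-sparse. This cover has the same graph $X$, and corresponds to a subgroup of index at most $R$ in $G$. Take all $G$-translates of the partitions constructed for that subgroup. The number of frontiers containing an edge increases by a factor of at most $R$, and the rest of the preceding proof applies unchanged.
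\end{proof}

\begin{proof}[Proof of Corollary~\ref{cori:density}]
Let $Q'\leq Q$ be nontrivial and finitely generated. Its core graph $\Theta$ is labelled by the automorphisms induced by the basis of $Q$, so it is $\kappa$-bounded with $\kappa$ independent of $Q'$. The corresponding $X$ is the part of the Cayley graph of $F\rtimes Q$ lying over a subtree of the Cayley tree of $Q$.

A hyperbolic bundle of this kind satisfies the flaring condition of~\cite{BF}, and flaring passes to subtrees with the same constants. Flaring in turn implies hyperbolicity, with a constant depending only on those constants and on $\kappa$; see~\cite[Thm.~4.3, Prop.~5.8]{MS}. So $\delta$ is also independent of $Q'$. When $Q'$ is cyclic, $\Theta$ is a circle, and the proof of Theorem~\ref{thmi:main} gives~(1).

For~(2), let $\lambda=1/8R$. The probability that two of the $2k$ words $w_i^{\pm1}$ have a common prefix of length greater than $\lambda\ell$ is at most a constant times $k^2(2q-1)^{-\lambda\ell}$. This tends to $0$ if $\theta<\lambda/2$. When there is no such prefix, $\Theta$ consists of a tree of diameter at most $2\lambda\ell$ and $k$ arcs of length at least $(1-2\lambda)\ell$. It is then $(2\lambda\ell,R)$-sparse once $\ell\geq2R$, and Theorem~\ref{thmi:graph} applies.
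\end{proof}

\end{document}
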